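\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{On the topology of the tree amplituhedron, with applications to other images of the nonnegative Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}
\vspace*{-1.5cm}
\end{center}

\begin{abstract}
An amplituhedron is the image of the nonnegative Grassmannian of $k$-planes in $\R^n$ under a $(k+m)\times n$ matrix $Z$ with positive maximal minors. The case $m=4$, called the tree amplituhedron, is the one that encodes scattering amplitudes. Amplituhedra are expected to be homeomorphic to closed balls. For $m=4$ and general $k$ and $n$, this has been established for one cyclically symmetric choice of~$Z$.

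In this paper, the tree amplituhedron is shown to be a closed ball for all $k$, $n$, and $Z$. The main tool is a uniform distance estimate, which follows from the sign variation property of matrices that are strictly sign-regular of a single order. The estimate allows $Z$ to be deformed with enough control near the boundary to apply recognition theorems for manifolds.

The same sign variation properties are then used to prove that the amplituhedron is a closed ball when $m=2$, and also for every $m$ when $n\le k+m+3$.
\end{abstract}

\section{Introduction}

A real matrix is \emph{strictly sign-regular of order $d$} ($SSR_d$) when its $d\times d$ minors are all positive or all negative. We say that $Z\in\R^{d\times n}$, with $d\le n$, is \emph{positive} if its minors of order $d$ are positive. Nothing is assumed about its entries or its smaller minors. Let $\Gr(k,n)$ be the manifold of $k$-dimensional subspaces of $\R^n$. The subset $\Gr_{\ge0}(k,n)$ [$\Gr_{>0}(k,n)$] consists of the subspaces that have a basis whose maximal minors are nonnegative [positive].

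Fix $k,m\ge1$ and $n\ge d:=k+m$. The \emph{amplituhedron} of a positive matrix $Z\in\R^{d\times n}$ is
\[
\A(Z):=\{ZV:\ V\in\Gr_{\ge0}(k,n)\}\subset\Gr(k,d).
\]
This is a compact semialgebraic set of dimension $N:=km$. It was introduced by Arkani-Hamed and Trnka~\cite{AHT}. For $m=4$ it is called the \emph{tree amplituhedron}, and it describes the tree-level amplitudes of planar $\mathcal N=4$ super Yang--Mills theory.

A basic question is whether $\A(Z)$ is always homeomorphic to a closed ball, see~\cite{GKL,BGPZ}. For $k=1$ it is a cyclic polytope. Karp and Williams~\cite{KW} settled the case $m=1$. Galashin, Karp, and Lam~\cite{GKL} settled the case $n=k+m$, and for even $m$ and arbitrary $k,n$ they treated one cyclically symmetric matrix $Z$. Blagojevi\'c, Galashin, Pali\'c, and Ziegler~\cite{BGPZ} settled the case where $n=k+m+1$ and $m$ is even. For $m=4$, Even-Zohar, Lakrec, and Tessler~\cite{ELT} identified the boundary of $\A(Z)$ and proved that the \emph{interior} is an open ball. To our knowledge, the question for the tree amplituhedron itself has remained open.

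There are two difficulties. The method of~\cite{GKL} uses a linear flow that preserves both $\Gr_{\ge0}(k,n)$ and $\ker Z$, and this is a restrictive condition on $Z$. Also, the closure of an open ball need not be a manifold, or even contractible, and the boundary of $\A(Z)$ is highly singular.

Our starting point is the paper of Alseidi, Margaliot, and Garloff~\cite{AMG}, which builds on the work of Gantmacher and Krein~\cite{GK}. Its guiding idea is that sign-regularity of \emph{one} order is already useful. It fixes the sign of one compound matrix, it separates vectors with few sign changes from vectors with many, and this separation persists along a time-varying system. We apply this idea at the order $k+m$, to a time-varying matrix $Z(t)$. The vectors that detect the boundary of the tree amplituhedron have so few sign changes that they stay uniformly away from $\ker Z(t)$.

Our contributions are: (1)~a proof that the tree amplituhedron is a closed ball for all $k$, $n$, and $Z$; (2)~a proof that for $m=2$ any two amplituhedra with the same $k,n$ are related by a diffeomorphism of the ambient Grassmannian, and hence are closed balls; and (3)~a proof that $\A(Z)$ is a closed ball for every $m$ when $n\le k+m+3$. For $m=3$ and $m\ge5$ we do not settle the question in general.

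Section~\ref{sec:pre} lists the known results that we use. Section~\ref{sec:main} treats the tree amplituhedron, and Section~\ref{sec:app} treats other values of $m$. Section~\ref{sec:conc} discusses what is left open.

\section{Preliminaries}\label{sec:pre}

For $x\in\R^n$, let $s^-(x)$ be the number of sign changes in the sequence of non-zero entries of $x$, with $s^-(0):=0$. A prime denotes transposition, and $D:=\operatorname{diag}(1,-1,1,\dots)\in\R^{n\times n}$. For $I\subset\{1,\dots,n\}$, we write $\R^I$ for the span of the unit vectors $e_i$, $i\in I$. We fix a Riemannian metric on $\Gr(k,d)$.

The set $\Gr_{>0}(k,n)$ is open and connected, and its closure is $\Gr_{\ge0}(k,n)$, see~\cite{GKL}. In particular, any two positive matrices of the same size are joined by a smooth path of positive matrices.

\begin{Proposition}\label{p:gk} (\cite[Chapter V]{GK}, see also \cite{Karp}.)
\begin{enumerate}[(i)]
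\item A subspace $V\in\Gr(k,n)$ lies in $\Gr_{\ge0}(k,n)$ if and only if $s^-(u)\le k-1$ for all $u\in V$.
\item If $Z\in\R^{d\times n}$ is positive then $D\ker Z\in\Gr_{>0}(n-d,n)$, and $s^-(x)\ge d$ for all non-zero $x\in\ker Z$.
\end{enumerate}
\end{Proposition}

As observed in~\cite{Karp}, it follows that $Z$ is injective on every $V\in\Gr_{\ge0}(k,n)$. Thus $V\mapsto ZV$ is smooth near $\Gr_{\ge0}(k,n)$.

By a \emph{Jacobi matrix} we mean a tridiagonal matrix whose sub- and superdiagonal entries are positive.

\begin{Proposition}\label{p:jac} (\cite{Schwarz,GK}, see also \cite{AMG}.)
Let $J\in\R^{n\times n}$ be a Jacobi matrix.
\begin{enumerate}[(i)]
\item For $t>0$ all the minors of $e^{tJ}$ are positive. Hence $e^{tJ}$ maps $\Gr_{\ge0}(k,n)$ into $\Gr_{>0}(k,n)$.
\item $J$ has real eigenvalues $\lambda_1>\dots>\lambda_n$, with eigenvectors $u^1,\dots,u^n$. Every non-zero $x$ in the span of $u^p,\dots,u^q$ satisfies $p-1\le s^-(x)\le q-1$.
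\end{enumerate}
\end{Proposition}

We next describe the boundary of $\A(Z)$. An \emph{adjacent pair} is a set $\{i,i+1\}$ with $1\le i<n$, or the set $\{n,1\}$. For even $m$, let $\I$ be the family of unions of $m/2$ disjoint adjacent pairs. For $I\in\I$, let $Z_I$ be the submatrix of $Z$ with columns in $I$. For $Y\in\Gr(k,d)$, choose a matrix $\hat Y$ whose columns are an orthonormal basis of $Y$, and put
\[
p_I(Z,Y):=\left|\det\begin{bmatrix}\hat Y& Z_I\end{bmatrix}\right|,\qquad F(Z,Y):=\prod_{I\in\I}p_I(Z,Y).
\]
These functions are continuous, and they are smooth where they are positive. Note that
\begin{equation}\label{e:zero}
p_I(Z,Y)=0\iff Zv\in Y\text{ for some non-zero }v\in\R^I.
\end{equation}
Let $\Omega(Z)$ and $\Sigma(Z)$ denote the interior and the boundary of $\A(Z)$ in $\Gr(k,d)$.

\begin{Proposition}\label{p:bd}
Let $m\in\{2,4\}$ and let $Z$ be positive. Then $\Sigma(Z)=\{Y\in\A(Z):F(Z,Y)=0\}$.
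\end{Proposition}

For $m=4$ this is the boundary theorem of~\cite[Section 8]{ELT}. For $m=2$ it follows from the sign flip description of $\A(Z)$ in~\cite[Section 5]{PSW}.

\begin{Proposition}\label{p:gkl} \cite{GKL}
\begin{enumerate}[(i)]
\item For even $m$ and all $k$ and $n\ge k+m$, there is a positive matrix $Z_*$ such that $\A(Z_*)$ is homeomorphic to a closed $N$-ball.
\item Let $O\subset\R^N$ be non-empty, open, and bounded. Suppose that a linear flow on $\R^N$ strictly decreases the norm of every non-zero vector, and maps the closure $\overline O$ into $O$ at every positive time. Then $\overline O$ is homeomorphic to a closed $N$-ball.
\end{enumerate}
\end{Proposition}

We also use three facts on tame sets~\cite{vdD,vdDM}. A pair of compact semialgebraic sets can be triangulated. A compact semialgebraic subset of a Grassmannian is a retract of one of its neighborhoods. The third fact is Hardt's triviality theorem.

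\begin{Proposition}\label{p:hardt} \cite{vdD,vdDM}
Let $S\subset\Sigma\subset\R\times\Gr(k,d)$ be compact subanalytic sets, with fibers $S_t\subset\Sigma_t$ over $t\in\R$. All but finitely many $t$ lie in an open interval $T$ over which the pair $(\Sigma,S)$ is homeomorphic to $T\times(\Sigma_t,S_t)$, by a fiber-preserving map that is the identity over $t$.
\end{Proposition}

Finally, we need two recognition theorems. Every point of a finite polyhedron has arbitrarily small neighborhoods that are open cones over its link. By a \emph{disk} in a space we mean a continuous map from the closed two-dimensional disk into it.

\begin{Proposition}\label{p:top}
Let $r\ge5$.
\begin{enumerate}[(i)]
\item (Edwards and Cannon \cite{Edwards,Cannon}, see \cite[Section 10.4]{Davis}.) Suppose that in a finite polyhedron the link of every point is simply connected and has the integral homology of the sphere $S^{r-1}$. Then the polyhedron is a topological $r$-manifold.
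\item (\v{C}ernavski\u{\i} and Daverman, see \cite{Dav} and \cite[Section 7.6]{DV}.) Let $\Sigma$ be a closed topological $(r-1)$-manifold embedded in a topological $r$-manifold $M$. Suppose that every point of $\Sigma$ has arbitrarily small open neighborhoods $U$ in $M$ such that every loop in $U\setminus\Sigma$ bounds a disk in $U\setminus\Sigma$. Then $\Sigma$ is locally flat in $M$.
\end{enumerate}
\end{Proposition}

\section{Main Results}\label{sec:main}

We begin with the auxiliary result on which the rest of the argument depends.

\begin{Lemma}\label{l:key}
Let $m$ be even, and let $\mathcal Z$ be a compact set of positive $d\times n$ matrices. There is a $c>0$ such that the following hold for all $Z\in\mathcal Z$, $V\in\Gr_{\ge0}(k,n)$, and $I\in\I$.
\begin{enumerate}[(i)]
\item Every $x\in V+\R^I$ satisfies $s^-(x)\le d-1$.
\item Every $v\in\R^I$ satisfies
\begin{equation}\label{e:key}
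\dist(Zv,ZV)\ge c\,\dist(v,V).
\end{equation}
\end{enumerate}
\end{Lemma}

{\sl Proof.}
We claim that changing the two entries of a vector in an adjacent pair increases $s^-$ by at most two. Replacing them by zeros does not increase $s^-$. Now insert the new values. If the pair lies between two non-zero entries, the increase is at most three, and it is even because the first and last non-zero entries are unchanged. In all other cases the new values are appended at the ends of the sequence of non-zero entries, and each adds at most one sign change. This proves the claim.

A vector in $V+\R^I$ differs from a vector in $V$ on $m/2$ adjacent pairs. By Proposition~\ref{p:gk}(i), it has at most $k-1+m=d-1$ sign changes. This is~(i).

The cone $\mathcal C:=\{x:s^-(x)\le d-1\}$ is closed, and by Proposition~\ref{p:gk}(ii) it meets $\ker Z$ only at zero. By compactness, there is a $c>0$ such that $|Zx|\ge c|x|$ for all $x\in\mathcal C$ and $Z\in\mathcal Z$. By~(i), $|Z(v-u)|\ge c|v-u|$ for every $u\in V$. Minimizing over $u$ gives~\eqref{e:key}.\eop

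Combining \eqref{e:zero} and \eqref{e:key} gives, for $V\in\Gr_{\ge0}(k,n)$,
\begin{equation}\label{e:lift}
p_I(Z,ZV)=0\iff V\cap\R^I\ne\{0\}.
\end{equation}
If $V\in\Gr_{>0}(k,n)$ then no non-zero vector in $V$ has $k$ zero entries. Since $n-m\ge k$, it follows that $F(Z,ZV)>0$. For $m\in\{2,4\}$, Proposition~\ref{p:bd} now yields
\begin{equation}\label{e:pos}
Z\Gr_{>0}(k,n)\subset\Omega(Z).
\end{equation}

Our main result is the following.

\begin{Theorem}\label{t:main}
Let $m=4$, $k\ge1$, and $n\ge k+4$. For every positive $Z\in\R^{(k+4)\times n}$, the amplituhedron $\A(Z)$ is homeomorphic to a closed ball of dimension $4k$. In particular, $\Sigma(Z)$ is homeomorphic to $S^{4k-1}$.
\end{Theorem}

\begin{Remark}
The proof deforms $Z$ and carries the interior of $\A(Z)$ along by a differential equation. We do not claim that the resulting maps extend to the boundary. What we use is that they have bounded speed, and that they distort two functions that vanish on parts of the boundary only by bounded factors.
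\end{Remark}

\subsection{Time-varying positive matrices}

In this subsection $m\in\{2,4\}$, and $Z(t)$, $t\in[a,b]$, is a smooth path of positive matrices. We abbreviate $\A_t:=\A(Z(t))$, and define $\Omega_t$, $\Sigma_t$, and $F_t$ in the same way. Put
\[
\A:=\{(t,Y):Y\in\A_t\},\qquad \Omega:=\{(t,Y):Y\in\Omega_t\}.
\]
The set $\A$ is compact, because it is a continuous image of $[a,b]\times\Gr_{\ge0}(k,n)$. By Proposition~\ref{p:bd}, $\Omega$ is the part of $\A$ where $F>0$.

\begin{Lemma}\label{l:open}
The set $\Omega$ is open in $[a,b]\times\Gr(k,d)$.
\end{Lemma}

{\sl Proof.}
Fix $V_*\in\Gr_{>0}(k,n)$. The set $\Omega_t$ is open and closed in $\{F_t>0\}$. By~\eqref{e:pos}, it contains the connected set $Z(t)\Gr_{>0}(k,n)$ as a dense subset. Thus $\Omega_t$ is the connected component of $\{F_t>0\}$ that contains $Z(t)V_*$.

Given $Y\in\Omega_t$, choose a compact connected subset of $\Omega_t$ that contains neighborhoods of $Y$ and of $Z(t)V_*$. For $s$ near $t$, this subset contains $Z(s)V_*$, and $F_s$ is positive on it. Hence it lies in $\Omega_s$.\eop

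Fix $I_0\in\I$ and a non-zero $v\in\R^{I_0}$, and define
\begin{equation}\label{e:rho}
\rho_t(Y):=\dist(Z(t)v,Y).
\end{equation}
By~\eqref{e:zero}, $\rho$ is positive, and therefore smooth, on $\Omega$. The next proof follows the usual pattern of isotopy lemmas~\cite{Mather}, with Lemma~\ref{l:key} supplying the bounds.

\begin{Proposition}\label{p:flow}
There are a constant $C$ and diffeomorphisms $h_{s,t}:\Omega_s\to\Omega_t$, $s,t\in[a,b]$, such that for every $Y\in\Omega_s$ each of the three quantities
\begin{equation}\label{e:three}
\dist(h_{s,t}(Y),Y),\qquad
\left|\log\frac{F_t(h_{s,t}(Y))}{F_s(Y)}\right|,\qquad
\left|\log\frac{\rho_t(h_{s,t}(Y))}{\rho_s(Y)}\right|
\end{equation}
is at most $C|t-s|$.
\end{Proposition}

{\sl Proof.}
We first show that there is a $C$ such that at every point $(\tau,Y)\in\Omega$ some tangent vector $\xi$ to $\Gr(k,d)$ at $Y$ satisfies
\begin{equation}\label{e:xi}
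|\xi|<C,\qquad |(\partial_t+\xi)\log F|<C,\qquad |(\partial_t+\xi)\log\rho|<C.
\end{equation}
Choose any $V\in\Gr_{\ge0}(k,n)$ with $Y=Z(\tau)V$. Put $Y(t):=Z(t)V$ and $\xi:=\dot Y(\tau)$. The map $(t,V)\mapsto Z(t)V$ is smooth near the compact set $[a,b]\times\Gr_{\ge0}(k,n)$, so $|\xi|$ is bounded independently of $\tau$ and $V$.

For the second bound, pick $I\in\I$. Let the columns of $U$ be an orthonormal basis of $V$, and let $M\in\R^{n\times d}$ consist of these columns followed by $e_i$, $i\in I$. By the Cauchy--Binet formula,
\begin{equation}\label{e:cb}
p_I(Z(t),Y(t))=\frac{\left|\sum_\alpha z_\alpha(t)M_\alpha\right|}{\sqrt{\det(U'Z(t)'Z(t)U)}},
\end{equation}
where $z_\alpha(t)>0$ and $M_\alpha$ are the maximal minors of $Z(t)$ and $M$. The matrix $M$ has rank $d$ by~\eqref{e:lift}. By Lemma~\ref{l:key}(i) and Proposition~\ref{p:gk}(i), its non-zero maximal minors have the same sign. The logarithmic derivative of the numerator in~\eqref{e:cb} is therefore at most $\max_{\alpha,t}|\dot z_\alpha(t)|/z_\alpha(t)$ in absolute value. The logarithmic derivative of the denominator is uniformly bounded by compactness. Summing over $I$ gives the second bound.

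For the third bound, let $\Pi(t)$ be the orthogonal projection onto $Y(t)^\perp$, and let $u$ be the point of $V$ closest to $v$. Since $\Pi(t)Z(t)u=0$ for all $t$,
\[
\rho_t(Y(t))=|\Pi(t)Z(t)(v-u)|.
\]
The norm of the derivative of $\Pi(t)Z(t)$ has a bound $C_1$ that does not depend on $t$ or $V$. Hence, by~\eqref{e:key},
\[
\left|\frac{d}{dt}\rho_t(Y(t))\right|\le C_1\dist(v,V)\le\frac{C_1}{c}\,\rho_t(Y(t)).
\]
This proves~\eqref{e:xi}.

The conditions~\eqref{e:xi} are open, and they are convex in $\xi$. By Lemma~\ref{l:open} and a partition of unity, there is a smooth vector field $\xi(t,Y)$ on $\Omega$ that satisfies them everywhere. Consider the system
\[
\dot Y=\xi(t,Y).
\]
Along a solution, $\log F$ has derivative at most $C$ in absolute value. The solution thus remains in a set of the form $\A\cap\{F\ge\varepsilon\}$ with $\varepsilon>0$, which is a compact subset of $\Omega$. So every solution exists on all of $[a,b]$. Let $h_{s,t}$ be the transition map from time $s$ to time $t$. Integrating~\eqref{e:xi} bounds the quantities in~\eqref{e:three}.\eop

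\subsection{The boundary of the tree amplituhedron}

From now until the end of this section, $m=4$. The next result collects the three properties that we need. Property~(i) is known~\cite{ELT}, and we include its short derivation.

\begin{Proposition}\label{p:three}
Let $Z$ be positive.
\begin{enumerate}[(i)]
\item $\Omega(Z)$ is homeomorphic to $\R^N$.
\item The identity map of $\A(Z)$ is a uniform limit of continuous maps into $\Omega(Z)$.
\item For every $Y_0\in\Sigma(Z)$, every disk in $\Sigma(Z)$ is a uniform limit of disks in $\Sigma(Z)\setminus\{Y_0\}$.
\end{enumerate}
\end{Proposition}

{\sl Proof.}
By Proposition~\ref{p:gkl}(i) and invariance of domain, $\Omega(Z_*)$ is homeomorphic to $\R^N$. Applying Proposition~\ref{p:flow} to a path from $Z_*$ to $Z$ gives~(i).

Now fix a Jacobi matrix $J$, and consider the path
\[
Z(t):=Ze^{tJ},\qquad |t|\le t_0,
\]
where $t_0>0$ is so small that every $Z(t)$ is positive. Since $Z(t)=Z(s)e^{(t-s)J}$, Proposition~\ref{p:jac}(i) and~\eqref{e:pos} give
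\begin{equation}\label{e:nest}
\A_t\subset\Omega_s\quad\text{for all }s<t.
\end{equation}
For $s<0$, the map $h_{s,0}$ is therefore defined on all of $\A_0$. It takes values in $\Omega_0$ and moves points by at most $C|s|$. This proves~(ii), for every positive matrix.

To prove~(iii), use Proposition~\ref{p:bd} and~\eqref{e:zero} to choose $I_0\in\I$ and a non-zero $v\in\R^{I_0}$ with $Zv\in Y_0$. Define $\rho$ by~\eqref{e:rho} with this $v$, and take $C$ and $h_{s,t}$ from Proposition~\ref{p:flow}. Put
\[
S_t:=\{Y\in\Sigma_t:\rho_t(Y)=0\}.
\]
Since $Y_0\in S_0$, it is enough to move disks off $S_0$. We do this in three steps.

\smallskip\noindent{\sl Step 1. For all but finitely many $t\in(-t_0,t_0)$, every disk in $\Sigma_t$ is a uniform limit of disks in $\Sigma_t\setminus S_t$.}

Let $S\subset\Sigma$ be the subsets of $[-t_0,t_0]\times\Gr(k,d)$ with fibers $S_t\subset\Sigma_t$. They are compact and subanalytic. By~\eqref{e:nest}, the sets $\Sigma_t$ are pairwise disjoint, so the projection $\pi:\Sigma\to\Gr(k,d)$ is an embedding. For $T=(t_1,t_2)\subset(-t_0,t_0)$, we claim that
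\begin{equation}\label{e:shell}
\bigcup_{t\in T}\Sigma_t=\Omega_{t_1}\setminus\A_{t_2}.
\end{equation}
The inclusion from left to right follows from~\eqref{e:nest}. Conversely, let $Y$ belong to the right-hand side, and let $t$ be the largest time with $Y\in\A_t$. Then $t_1\le t<t_2$, and $Y\notin\Omega_t$ by Lemma~\ref{l:open}. Hence $t\in T$ and $Y\in\Sigma_t$.

Choose $t$ and $T$ as in Proposition~\ref{p:hardt}. Then the open set~\eqref{e:shell} is homeomorphic to $T\times\Sigma_t$. Projecting onto the second factor gives a retraction $r$ of this open set onto $\Sigma_t$, which maps points outside $\pi(S)$ to points outside $S_t$.

By Proposition~\ref{p:gk}(ii), $Z(s)v\ne0$ for all $s$. Hence the $k$-planes containing $Z(s)v$ form a copy of $\Gr(k-1,k+3)$, of dimension $N-4$. Letting $s$ vary, we see that $\pi(S)$ lies in a smooth image of a manifold of dimension $N-3$. By general position, a disk in $\Sigma_t$ is a uniform limit of smooth disks in the open set~\eqref{e:shell} that avoid $\pi(S)$. Composing these disks with $r$ completes Step~1.

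\smallskip\noindent{\sl Step 2. For all $s,t$ and every $\delta>0$, there is a continuous map $g:\Sigma_s\to\Sigma_t$ such that}
\begin{equation}\label{e:transport}
\dist(g(Y),Y)\le C|t-s|+\delta,\qquad \rho_t(g(Y))\ge e^{-C|t-s|}\rho_s(Y)-\delta
\end{equation}
{\sl for all $Y\in\Sigma_s$.}

By~(ii), applied to $Z(s)$, there are continuous maps $q_j:\Sigma_s\to\Omega_s$ that converge uniformly to the inclusion. Then $F_s\circ q_j\to0$ uniformly. By Proposition~\ref{p:flow}, also $F_t\circ h_{s,t}\circ q_j\to0$ uniformly. Since $\A_t$ is compact, the image of $h_{s,t}\circ q_j$ lies in any given neighborhood of $\Sigma_t$ once $j$ is large.

Let $r_t$ be a retraction of a neighborhood of $\Sigma_t$ onto $\Sigma_t$, and put $g:=r_t\circ h_{s,t}\circ q_j$. As $j\to\infty$, the displacements caused by $q_j$ and by $r_t$ tend to zero uniformly. The functions $\rho_s$ and $\rho_t$ are uniformly continuous, so Proposition~\ref{p:flow} gives~\eqref{e:transport} for large $j$.

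\smallskip\noindent{\sl Step 3. Conclusion.}

Let $f$ be a disk in $\Sigma_0$, and let $\varepsilon>0$. Choose a time $t$ to which Step~1 applies, with $C|t|<\varepsilon$. By Step~2, there is a disk in $\Sigma_t$ within distance $2\varepsilon$ of $f$. By Step~1, there is then a disk $f_1$ in $\Sigma_t\setminus S_t$ within distance $3\varepsilon$ of $f$. By compactness, $\rho_t\circ f_1\ge\sigma$ for some $\sigma>0$.

Apply Step~2 from time $t$ to time $0$, with $\delta<\min(\varepsilon,e^{-C|t|}\sigma)$. The image of $f_1$ is a disk in $\Sigma_0$ within distance $5\varepsilon$ of $f$, and $\rho_0$ is positive on it. In particular, it avoids $Y_0$.\eop

\subsection{Recognizing the ball}

It remains to show that these three properties characterize a ball. The argument is a polyhedral version of standard reasoning about $Z$-set compactifications, see, e.g.,~\cite{AG}. We give it in full.

\begin{Lemma}\label{l:ball}
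Let $P$ be a finite polyhedron, let $\Sigma\subset P$ be a subpolyhedron, and let $N\ge6$. Suppose that:
\begin{enumerate}[(a)]
\item $P\setminus\Sigma$ is homeomorphic to $\R^N$;
\item the identity map of $P$ is a uniform limit of continuous maps into $P\setminus\Sigma$;
\item for every $y\in\Sigma$, every disk in $\Sigma$ is a uniform limit of disks in $\Sigma\setminus\{y\}$.
\end{enumerate}
Then $P$ is homeomorphic to a closed $N$-ball with boundary $\Sigma$.
\end{Lemma}

{\sl Proof.}
Pick $y\in\Sigma$, and subdivide so that $y$ is a vertex. Let $L$ and $\Lambda$ be its links in $P$ and in $\Sigma$, and let $U$ be its open star in $P$. Then $U$ and $U\cap\Sigma$ are open cones over $L$ and $\Lambda$.

We first show that $U\setminus\Sigma$ and $L$ are contractible. They are non-empty by~(b). A map of a sphere of any dimension into $U\setminus\Sigma$ extends to a map of a ball into the cone $U$. By~(b), this extension can be approximated arbitrarily well by a map into $U\setminus\Sigma$. If the approximation is close enough, its restriction to the sphere is homotopic in $U\setminus\Sigma$ to the original map. So $U\setminus\Sigma$ is connected with trivial homotopy groups, and hence contractible. The same reasoning applies to $U\setminus\{y\}$, which is homotopy equivalent to $L$.

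Next we use cohomology with compact supports. We have $H^j_c(U)\cong\tilde H^{j-1}(L)=0$ for all $j$. The long exact sequence for the closed subset $U\cap\Sigma$ of $U$, together with Poincar\'e duality for the contractible $N$-manifold $U\setminus\Sigma$, gives
\[
\tilde H^{j-1}(\Lambda)\cong H_c^j(U\cap\Sigma)\cong H_c^{j+1}(U\setminus\Sigma)\cong H_{N-j-1}(U\setminus\Sigma).
\]
Thus $\Lambda$ has the homology of $S^{N-2}$, and in particular it is connected. A loop in $(U\cap\Sigma)\setminus\{y\}$ bounds a disk in the cone $U\cap\Sigma$. Using~(c) in the same way as we used~(b) shows that $\Lambda$ is simply connected. By Proposition~\ref{p:top}(i), $\Sigma$ is a closed topological $(N-1)$-manifold.

Let $M$ be the polyhedron obtained by gluing two copies of $P$ along $\Sigma$. The link of $y$ in $M$ consists of two copies of $L$ glued along $\Lambda$. By van Kampen's theorem and the Mayer--Vietoris sequence, it is simply connected and has the homology of $S^{N-1}$. The same holds for the link of a point outside $\Sigma$, since such a point has a Euclidean neighborhood. By Proposition~\ref{p:top}(i), $M$ is a topological $N$-manifold.

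Removing $\Sigma$ from an open star of $y$ in $M$ leaves two disjoint contractible sets, and these stars can be taken arbitrarily small. By Proposition~\ref{p:top}(ii), $\Sigma$ is locally flat in $M$. Each of its two local sides lies in one copy of $P\setminus\Sigma$, and both copies occur by~(b). So $P$ is a compact manifold with boundary $\Sigma$ and interior homeomorphic to $\R^N$.

The boundary $\Sigma$ has a collar in $P$~\cite{Brown62}. Since $\R^N$ has one end and is simply connected at infinity, $\Sigma$ is connected and simply connected. Since $P$ is contractible, Lefschetz duality shows that $\Sigma$ has the homology of $S^{N-1}$. It is thus a homotopy sphere of dimension at least five, and hence is homeomorphic to $S^{N-1}$~\cite{Newman}. The middle level of the collar is now a bicollared sphere in $\R^N$, and the compact region that it bounds is homeomorphic to $P$. By the generalized Schoenflies theorem~\cite{Brown60}, this region is a closed ball.\eop

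{\sl Proof of Theorem~\ref{t:main}.}
For $k=1$, the amplituhedron is a convex polytope of dimension four. For $k\ge2$ we have $N\ge8$. Triangulate the semialgebraic pair $(\A(Z),\Sigma(Z))$. Proposition~\ref{p:three} supplies the three hypotheses of Lemma~\ref{l:ball}.\eop

\begin{Remark}
Hypothesis~(c) cannot be omitted. Let $B$ be a compact contractible piecewise linear manifold of dimension $N-1$ whose boundary is not simply connected. Let $P$ be the cone over $B$, and let $\Sigma$ be the union of the base and the cone over $\partial B$. Then (a) and~(b) hold, but $\Sigma$ is not a manifold at the apex. This is why Proposition~\ref{p:flow} has to control $\rho$ as well as $F$.
\end{Remark}

\section{Applications to Other Amplituhedra}\label{sec:app}

\subsection{The case $m=2$}

For $m=2$ the general position argument in Step~1 is not available, because the codimension is too small. On the other hand, the vector field can now be chosen smooth across the boundary.

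\begin{Theorem}\label{t:two}
Let $m=2$, and let $Z$ and $\tilde Z$ be positive $(k+2)\times n$ matrices. Then a diffeomorphism of $\Gr(k,k+2)$ maps $\A(Z)$ onto $\A(\tilde Z)$. In particular, $\A(Z)$ is homeomorphic to a closed $2k$-ball.
\end{Theorem}

{\sl Proof.}
Join the two matrices by a smooth path $Z(t)$ of positive matrices. It suffices to find, near every point of $\A$, a smooth vector field $\xi(t,Y)$ such that $(\partial_t+\xi)\log F$ is bounded on $\{F>0\}$. Indeed, a partition of unity then gives a smooth time-varying field on all of $\Gr(k,d)$ that has this property near $\A$. As in Proposition~\ref{p:flow}, its transition maps carry $\Omega_s$ onto $\Omega_t$. They therefore carry the closure $\A_s$ onto $\A_t$. The last assertion then follows from Proposition~\ref{p:gkl}(i).

Fix a base point $(\tau,Z(\tau)V)$, with $V\in\Gr_{\ge0}(k,n)$. Near it, choose a smooth $2\times d$ matrix $Q(Y)$ with kernel $Y$. Put $X:=Q(Y)Z(t)$, and denote the columns of $X$ by $x_1,\dots,x_n$. Up to a smooth positive factor, $F$ is the product of the numbers $|\det(x_i,x_{i+1})|$ over all adjacent pairs.

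At the base point, arrange the columns on a circle. Call two non-zero columns $x_p,x_q$ \emph{linked} if they are parallel and only zero columns lie between them, going from $p$ to $q$. Maximal chains of linked columns, together with the zero columns inside them, form \emph{blocks}. A block may be a single column, and there are at least two blocks because $X$ has rank two. Consecutive blocks are separated by a possibly empty \emph{gap} of zero columns.

Let $V_0\subset\R^n$ be spanned by the vectors $e_i$ with $x_i=0$, and by the linear relations $v^{pq}\in\R^{\{p,q\}}$ between linked columns. We claim that $V_0\subset V$. If $x_i=0$ then $Z(\tau)e_i\in Z(\tau)V$, so $e_i\in V$ by~\eqref{e:key}. For linked columns, there is a $u\in V$ with $u-v^{pq}\in\ker Z(\tau)$. The entries of $u$ strictly between $p$ and $q$ can be changed at will without leaving $V$. Delete from $u-v^{pq}$ one adjacent pair of entries in the cyclic interval from $p$ to $q$, choosing the pair $\{n,1\}$ if the interval passes from $n$ to $1$. What remains is a subsequence of a vector in $V$. As in Lemma~\ref{l:key}, it follows that $s^-(u-v^{pq})\le k+1=d-1$. So $v^{pq}=u$ by Proposition~\ref{p:gk}(ii). This proves the claim, and hence
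\begin{equation}\label{e:v0}
V_0\cap\ker Z(\tau)=\{0\}.
\end{equation}

Keep the division of the indexes into blocks and gaps fixed near the base point. Given a family $G=(G_b)$ of $2\times2$ matrices, one for each block, define a $2\times n$ matrix $\eta_G$ as follows. If $i$ lies in block $b$, its $i$th column is $\eta_i:=G_bx_i$. If $i$ lies in a gap flanked by the linearly independent columns $x_p,x_q$, then $\eta_i:=Hx_i$, where $H$ is determined by $Hx_p=\eta_p$ and $Hx_q=\eta_q$. Any two adjacent columns are multiplied by one and the same smooth matrix. So the derivative of $\det(x_i,x_{i+1})$ in the direction $\eta_G$ is a smooth multiple of $\det(x_i,x_{i+1})$.

At the base point, $\eta_G$ ranges over all $2\times n$ matrices that annihilate $V_0$. By~\eqref{e:v0}, the linear map $G\mapsto\eta_G|_{\ker Z(t)}$ is onto at the base point, and hence nearby. We can thus choose $G$ smoothly in $(t,Y)$ so that $\eta_G=Q\dot Z$ on $\ker Z(t)$. Then $\eta_G-Q\dot Z=RZ$ for a smooth $2\times d$ matrix $R$. There is a unique decomposition $R=dQ(\xi)+R_0Q$, with $\xi$ a tangent vector at $Y$ and $R_0\in\R^{2\times2}$, and both depend smoothly on $(t,Y)$. We obtain
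\[
(\partial_t+\xi)X=Q\dot Z+dQ(\xi)Z=\eta_G-R_0X.
\]
Hence $(\partial_t+\xi)\log F$ is bounded near the base point.\eop

\subsection{Matrices with a kernel of dimension at most three}

For small kernels, the linear flow required by the method of~\cite{GKL} exists for every $Z$.

\begin{Lemma}\label{l:jac}
If $Z\in\R^{d\times n}$ is positive and $n\le d+3$, then $\ker Z$ is invariant under some Jacobi matrix.
\end{Lemma}

{\sl Proof.}
Put $\ell:=n-d$. The case $\ell=0$ is trivial. Otherwise, by Proposition~\ref{p:gk}(ii), $D\ker Z$ is the row space of a positive $\ell\times n$ matrix with columns $b_1,\dots,b_n$. Put $b_0:=b_{n+1}:=0$. It suffices to find $A\in\R^{\ell\times\ell}$ such that
\begin{equation}\label{e:rec}
Ab_i=\alpha_ib_{i-1}+\gamma_ib_i+\beta_ib_{i+1},\qquad \alpha_i,\beta_i>0,\quad \gamma_i\in\R,
\end{equation}
for all $i$. Indeed, the tridiagonal matrix $T$ with rows $(\alpha_i,\gamma_i,\beta_i)$ then preserves $D\ker Z$, and $-DTD$ is a Jacobi matrix that preserves $\ker Z$.

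\noindent{\sl Case 1: $\ell=1$.} Take $A=0$ and $\alpha_i=\beta_i=1$, and solve for $\gamma_i$.

\noindent{\sl Case 2: $\ell=2$.} Define $A$ by $Ab_1=b_2$ and $Ab_n=b_{n-1}$. For $1<i<n$, the vector $b_i$ is a combination of $b_{i-1}$ and $b_{i+1}$ with positive coefficients. Adding a large multiple of this relation to any expansion of $Ab_i$ gives~\eqref{e:rec}.

\noindent{\sl Case 3: $\ell=3$.} The vectors $b_i$ generate, in cyclic order, the edges of a cone over a convex $n$-gon. Choose linear functionals $\varphi_1,\varphi_n,\psi$ that are nonnegative on this cone and vanish, among the $b_i$, exactly at $b_1$, at $b_n$, and at both $b_1$ and $b_n$, respectively. Let $w$ be an interior point of the cone, and put
\[
Ax:=\varphi_n(x)b_2+\varphi_1(x)b_{n-1}+\psi(x)w.
\]
Then~\eqref{e:rec} holds for $i=1$ and $i=n$. For $1<i<n$, the vector $Ab_i$ is interior to the cone. Its first and third coordinates in the basis $b_{i-1},b_i,b_{i+1}$ are therefore positive, because these coordinates define the two facets that contain $b_i$.\eop

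\begin{Theorem}\label{t:small}
Let $k,m\ge1$ and $k+m\le n\le k+m+3$. For every positive $Z$, the amplituhedron $\A(Z)$ is homeomorphic to a closed $km$-ball.
\end{Theorem}

{\sl Proof.}
Let $J$ be a Jacobi matrix as in Lemma~\ref{l:jac}, with eigenvalues $\lambda_i$ and eigenvectors $u^i$ as in Proposition~\ref{p:jac}. The invariant subspace $\ker Z$ is spanned by $n-d$ eigenvectors, each with at least $d$ sign changes. These must be $u^{d+1},\dots,u^n$. Hence $Zu^1,\dots,Zu^d$ is a basis of $\R^d$.

We now argue as in~\cite{GKL}. A non-zero combination of $u^{k+1},\dots,u^n$ has at least $k$ sign changes, so it lies in no $V\in\Gr_{\ge0}(k,n)$. Every such $V$ therefore has a unique basis of the form
\[
u^i+\sum_{j>k}a_{ij}u^j,\qquad i=1,\dots,k.
\]
In these coordinates, $V\mapsto ZV$ is the linear projection that keeps the $a_{ij}$ with $j\le d$. Thus $O:=Z\Gr_{>0}(k,n)$ is a bounded open subset of $\R^N$, and its closure is $\A(Z)$. The flow $e^{tJ}$ multiplies $a_{ij}$ by $e^{-t(\lambda_i-\lambda_j)}$. It descends to a linear flow on $\R^N$ that strictly decreases norms. By Proposition~\ref{p:jac}(i), this flow maps $\A(Z)$ into $O$ for $t>0$. Proposition~\ref{p:gkl}(ii) completes the proof.\eop

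Theorem~\ref{t:small} covers cases in which the description of the boundary in Proposition~\ref{p:bd} fails.

\begin{Example}\label{x:six}
Let $k=2$, $m=6$, and $n=9$, and let $Z$ be the positive matrix defined by $(Zx)_i=x_i+x_{i+1}$. Represent $V$ by a $9\times2$ matrix with rows $v_i$. Put $\Delta_{ij}:=\det(v_i,v_j)$, $a:=v_1+v_2$, $b:=v_4+v_5$, $c:=v_7+v_8$, and
\[
\Phi:=\det(b,c)\Delta_{12}+\det(a,c)\Delta_{45}+\det(a,b)\Delta_{78}.
\]
The identity $\det(b,c)a-\det(a,c)b+\det(a,b)c=0$ shows that $\Phi$ is unchanged when every $v_i$ is replaced by $v_i+(-1)^iw$, for any $w\in\R^2$. A change of basis multiplies $\Phi$ by a square. So the sign of $\Phi$ depends only on $ZV$, and it is nonnegative on $\A(Z)$.

Now take $v_i=(1,g_i)$, with $(g_1,\dots,g_9)=(0,0,1,2,2,3,4,4,5)$. Then $V\in\Gr_{\ge0}(2,9)$ and $\Phi=0$. Decreasing $g_2$ slightly makes $\Phi$ negative, so $ZV\in\Sigma(Z)$. However, any three of the $v_i$ span $\R^2$, so $F(Z,ZV)>0$ by~\eqref{e:lift}.
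\end{Example}

\section{Conclusions}\label{sec:conc}

The matrix that defines an amplituhedron is sign-regular of only one order. We used the resulting gap in the number of sign changes to obtain the uniform estimate~\eqref{e:key}. Together with the known description of the boundary and with recognition theorems for manifolds, this estimate shows that every tree amplituhedron is a closed ball. Related arguments gave the same conclusion for $m=2$ and for $n\le k+m+3$.

Our results do not decide the cases where $m=3$ or $m\ge5$, $k\ge2$, and $n\ge k+m+4$. For even $m\ge6$, Lemma~\ref{l:key} remains valid, but Example~\ref{x:six} shows that the boundary has parts on which $F$ does not vanish. Extending the method would require bounds like~\eqref{e:xi} for functions that define these parts.

Theorem~\ref{t:main} also does not show that the decomposition of the boundary sphere into faces is independent of $Z$. It would be interesting to know whether, for $m=4$, the maps $h_{s,t}$ can be chosen to extend to homeomorphisms of the closed amplituhedra.

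\end{document}
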